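\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\dz}{\partial_{\bar z}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\jb}[1]{\langle #1\rangle}
\title[BRUNO'S CONDITION AND ELLIPTIC CURVES]{BRUNO'S CONDITION IS OPTIMAL FOR NEIGHBOURHOODS OF ELLIPTIC CURVES}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Arnold proved that an elliptic curve in a complex surface has a linearisable neighbourhood if its normal bundle is Diophantine. I show that the necessary and sufficient hypothesis in this theorem is Bruno's condition.
\end{abstract}
\maketitle

\section*{Introduction}

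Grauert's formal principle asks whether the germ of a complex manifold along a compact submanifold is determined by its formal completion. For a smooth curve in a surface, it holds when the self-intersection is negative~\cite{Gr} or positive~\cite{CG}. Arnold discovered in 1976 that the remaining case involves small divisors~\cite{Ar}.

Let $C$ be an elliptic curve whose normal bundle $L$ has degree zero and is not torsion, and let $d_k$ be the distance from $L^k$ to the trivial bundle. The neighbourhood of $C$ is always formally isomorphic to that of the zero section of $L$. Arnold showed that the two are biholomorphic if $d_k\geq ck^{-\tau}$, and that they need not be if $d_k$ is extremely small for infinitely many $k$. Ueda obtained related results in every genus~\cite{Ue}. Gong and Stolovitch later proved a general linearisation theorem under a condition of Bruno type~\cite{Br,GS}. Non-linearisable neighbourhoods occur even in rational surfaces~\cite{FT}.

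To my knowledge, the optimal hypothesis has remained unknown. For germs of one variable, Yoccoz proved that it is Bruno's condition~\cite{Yo}. By suspension, his theorem settles the case where the unitary holonomy of $L$ is cyclic. But these bundles form a countable union of real curves in the torus $\operatorname{Pic}^0(C)$. A general $L$ has two independent rotation numbers and no underlying map of one variable. With several frequencies, moreover, Bruno's condition is not always optimal~\cite{AC}.

In this paper I prove that it is optimal for every elliptic curve and every non-torsion $L$ of degree zero (Theorem~\ref{T:main}). I also prove the counterpart of Yoccoz's inequalities: up to a bounded error, the logarithm of the smallest radius of linearisation is minus the Bruno function (Theorem~\ref{T:radius}). The sufficiency of the condition should be regarded as known. The necessity and the two-sided estimate are new.

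The proof of sufficiency follows Garay's abstract KAM theorem~\cite{Ga}. There, a normalising transformation is an infinite product of exponentials acting on a directed system of Banach spaces. Each factor is paid for by a loss of radius, and Bruno's condition makes the total loss finite. This scheme also gives the lower bound on the radius. For necessity, I show by a gluing construction that the loss of radius at each of its significant steps is unavoidable.

The mechanism can be seen on the vector field
$$\alpha\, v(1-v^q)\,\partial_v,\qquad |\alpha|\ll1 .$$
It is linearised by the exponential of $v^{q+1}\partial_v/q$, which is the map
$$U(v)=v(1-v^q)^{-1/q}.$$
This series has radius one, although the relative perturbation $\alpha v^q$ is at most one up to the radius $|\alpha|^{-1/q}$. So a small divisor of order $q$ costs a factor $|\alpha|^{1/q}$. To accumulate such costs in one example, one would like to place the next obstruction in the coordinate $U$ and pull it back. The result is singular along the $q$ slits where $U$ is not defined. We shall see that near the slits every sufficiently small perturbation can be straightened, and that the slits can therefore be filled in.

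Building an example from the finest scale outwards is Yoccoz's idea. The gluing below takes the place of his inverse renormalisation, and it uses a nonlinear Cousin problem of a classical kind (compare~\cite{Fo}). The passage from finite stages to a divergent example by polynomial dependence on parameters goes back to Ilyashenko and P\'erez-Marco~\cite{Il,PM}.

\section{Neighbourhoods and vector fields}

Fix an elliptic curve $C=\C/\Gamma$. For $\mu\in\C$ put
$$e_\mu(z)=\exp(\mu\bar z-\bar\mu z),\qquad \jb\mu=1+|\mu| .$$
Then $|e_\mu|=1$ and $\dz e_\mu=\mu e_\mu$. The $\mu$ for which $e_\mu$ is $\Gamma$-periodic form a lattice $\Lambda$.

Let $L_a$ be the bundle $C\times\C$ whose holomorphic sections are the solutions of $\dz s=as$. The map $a\mapsto L_a$ identifies $\C/\Lambda$ with $\operatorname{Pic}^0(C)$. The holomorphic functions on the total space of $L_a$ are those annihilated by $\partial_{\bar w}$ and by
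$$D=\dz+aw\partial_w .$$
We take $a$ in a fixed bounded fundamental domain of $\Lambda$. We assume throughout that $L_a$ is not torsion, that is,
$$d_k:=\operatorname{dist}(ka,\Lambda)>0\qquad\text{for all }k\geq1 .$$
The letter $K$ denotes positive constants which depend only on $\Gamma$ and on this domain.

\begin{definition}
A neighbourhood of a compact curve is a germ of smooth complex surface along it. It is linearisable if it is biholomorphic to the germ of the normal bundle along the zero section. It is flat if the curve has local equations whose quotients are locally constant.
\end{definition}

Flatness is the conclusion of Ueda's theorem. A linearisable neighbourhood with normal bundle $L_a$ is flat, with equations $w/e_a(z)$.

Our examples will belong to the following family. Let $E$ be the Banach space of series
$$f=\sum_{\mu\in\Lambda,\ k\geq1}f_{\mu,k}\,e_\mu w^k,\qquad |f|:=\sum|f_{\mu,k}|\jb\mu^2<\infty ,$$
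and put
$$D_f=\dz+(a+f)\,w\partial_w .$$
The fields $D_f$ and $\partial_{\bar w}$ commute. They define a formally integrable almost complex structure of class $C^2$ on $C\times\{|w|<1\}$, and such a structure is integrable~\cite{NW}. We get a surface $X_f$ whose holomorphic functions are the $C^1$ functions annihilated by these two fields. If $A(z)w+O(w^2)$ is holomorphic, then $\dz A=-aA$. Hence the curve $C=\{w=0\}$ has normal bundle $L_a$.

We look for a formal series
\begin{equation}\label{e:phi}
\varphi_f=w+\sum_{k\geq2}\varphi_k(z)w^k\qquad\text{with}\qquad D_f\varphi_f=a\varphi_f .
\end{equation}
With $\varphi_1=1$ and $f=\sum f_k(z)w^k$, the equation reads
$$(\dz+(k-1)a)\varphi_k=-\sum_{j<k}j\varphi_jf_{k-j}.$$
Since $d_{k-1}>0$, it has a unique solution with $C^1$ coefficients. The coefficient $\varphi_k$ is a continuous polynomial in $f$ of degree less than $k$.

\begin{lemma}\label{L:flat}
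The neighbourhood $X_f$ is formally linearisable. If it is flat, there is $M$ such that $\sup_C|\varphi_k|\leq M^k$ for all $k$.
\end{lemma}

\begin{proof}
The functions $z$ and $\varphi_f/e_a$ are annihilated by $D_f$. Their expansions in a holomorphic chart of $X_f$ therefore have holomorphic coefficients, and $(z,w)\mapsto(z,\varphi_f)$ is a formal isomorphism onto $L_a$.

Let $W_i=A_i(z)w+O(w^2)$ be local equations with locally constant quotients. The functions $W_i/A_i$ glue to a function on some set $C\times\{|w|\leq r\}$. It solves \eqref{e:phi}, because $\dz A_i=-aA_i$. So it equals $\varphi_f$, and Cauchy's inequalities give the bound.
\end{proof}

\begin{definition}
We denote by $\rho(f)$ the largest $r\in[0,1]$ such that $\varphi_f(z,\cdot)$ converges on $\{|w|<r\}$ for every $z$. For $\eta>0$ we put
$$R(\eta)=\inf\{\rho(f): f\in E,\ |f|\leq\eta\}.$$
\end{definition}

An arbitrary neighbourhood is described by a similar vector field, with an additional horizontal term. We regard $C$ as the real locus $\{z'=\bar z\}$ of $\C^2/\Gamma$, where $\gamma$ acts on $(z,z')$ by the translation $(\gamma,\bar\gamma)$. Real analytic objects are extended by substituting $z'$ for $\bar z$.

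\begin{lemma}\label{L:model}
Let $X$ be a neighbourhood of $C$ with normal bundle $L_a$. There is a field $P=\xi_1\partial_z+\xi_2w\partial_w$, with $\xi_1,\xi_2$ holomorphic near $C\times\{0\}$ in $(\C^2/\Gamma)\times\C$ and zero on $w=0$, which has the following property. If the equations
$$(D+P)(z+\zeta)=0,\qquad (D+P)\varphi=a\varphi$$
have holomorphic solutions $\zeta=O(w)$, $\varphi=w+O(w^2)$ near $C\times\{0\}$, then $X$ is linearisable.
\end{lemma}

\begin{proof}
The manifold $S=\{|z'-\bar z|<1\}/\Gamma$ is a logarithmically convex Reinhardt domain in $(\C^*)^2$, so it is Stein. Let $\pi:S\to C$ be the map $(z,z')\mapsto z$. The constant frame of $L_a$ is $e^{-a\bar z}$ times a local holomorphic frame. It thus extends to a holomorphic frame of $\pi^*L_a$, which lifts to a section $n$ of $\pi^*TX$.

The graph of $\pi$ in $S\times X$ has normal bundle $\pi^*TX$. A Stein submanifold has a neighbourhood biholomorphic to a neighbourhood of the zero section of its normal bundle, by a map inducing the identity on that bundle~\cite{Siu}. Evaluate this map at $wn$ and project to $X$. We get a holomorphic map $\Theta(z,z',w)$ which, in suitable local coordinates on $X$, is
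$$\Theta=\big(z+O(w),\ e^{-az'}w+O(w^2)\big).$$
Its Jacobian in $(z,w)$ is invertible along $w=0$. So a unique field $\partial_{z'}+(\ast)\partial_z+(\ast)\partial_w$ annihilates $\Theta$, and the formula shows that it has the form $D+P$.

Given $\zeta$ and $\varphi$, the map $\Phi=(z+\zeta,z',\varphi)$ carries $D+P$ to $D$. The restriction of $\Theta\circ\Phi^{-1}$ to $z'=\bar z$ is then annihilated by $D$ and $\partial_{\bar w}$. It is a holomorphic map from a neighbourhood of the zero section of $L_a$ to $X$. It is the identity on $C$, and its differential is invertible along $C$.
\end{proof}

\section{Scales and exponentials}

Fix $\kappa\geq0$. For a series $F=\sum F_{\mu,k}e_\mu w^k$ and for $r>0$, $t\geq0$, we put
$$|F|_{r,t}=\sum|F_{\mu,k}|\,\jb\mu^2e^{\kappa t|\mu|}r^k .$$
These are Banach algebra norms which increase with $r$ and $t$. They define a directed system of Banach spaces, as in~\cite{Ga}.

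By a \emph{field} we mean an expression $Y=\xi_1\partial_z+\xi_2w\partial_w$ with $\xi_1,\xi_2=O(w)$. Its norm is $|\xi_1|_{r,t}/\kappa+|\xi_2|_{r,t}$. The value $\kappa=0$ is reserved for the family $X_f$, and in that case we admit only fields with $\xi_1=0$.

A field has \emph{order at least $m$} if $\xi_1,\xi_2=O(w^m)$. Orders add under the bracket. For a field of order at least $m$,
\begin{equation}\label{e:schwarz}
|Y|_{r',t}\leq(r'/r)^m|Y|_{r,t},\qquad r'\leq r .
\end{equation}
The next lemma is the estimate behind \cite[Proposition 2.4]{Ga}.

\begin{lemma}\label{L:exp}
Let $b$ be a field, let $0<h\leq t$, and put $\nu=|b|_{r,t}/h$. For all $n\geq0$,
$$|b^nF|_{re^{-h},t-h}\leq n!\,\nu^n|F|_{r,t},\qquad |(\ad b)^nY|_{re^{-h},t-h}\leq n!\,(2\nu)^n|Y|_{r,t}.$$
\end{lemma}

\begin{proof}
Since $xe^{-hx}\leq1/(eh)$ for $x\geq0$, we have $|bF|_{re^{-h},t-h}\leq(\nu/e)|F|_{r,t}$. The fields $\partial_z$ and $w\partial_w$ commute, so $\ad b$ satisfies the same bound with $2\nu$. Apply these bounds $n$ times with step $h/n$, and use $n^n\leq e^nn!$.
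\end{proof}

\section{The Bruno function}

\begin{definition}
Put $p(k)=\max(1,1/d_1,\dots,1/d_k)$. The Bruno function of $L_a$ is
$$B(a)=\sum_{k\geq1}\frac{\log p(k)}{k(k+1)} .$$
We say that $L_a$ satisfies Bruno's condition if $B(a)$ is finite.
\end{definition}

Equivalently, $\sum2^{-n}\log p(2^n)$ is finite. In the language of~\cite{Ga}, the sequence $(p(2^n))$ is tamed.

Only a sparse set of divisors matters. Call $q\geq1$ \emph{resonant} if $d_q<d_k$ for all $k<q$ and $d_q\leq e^{-\sqrt q}$. Let $q_1<q_2<\cdots$ be the resonant integers, which may be finite in number or absent. Put
$$\delta_n=d_{q_n},\qquad B_*(a)=\sum_n\frac{\log(1/\delta_n)}{q_n}.$$

\begin{lemma}\label{L:arith}
The following estimates hold:
\begin{enumerate}
\item[i)] $1/\delta_n\leq Kq_{n+1}$;
\item[ii)] $\sum_nq_n^{-1/2}\leq K$;
\item[iii)] $p(k)\leq e^{\sqrt k}\prod_{q_n\leq k}\delta_n^{-1}$;
\item[iv)] $B_*(a)-K\leq B(a)\leq B_*(a)+K$.
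\end{enumerate}
\end{lemma}

\begin{proof}
Write $q=q_n$ and $q'=q_{n+1}$. Choose $x\in qa+\Lambda$ and $x'\in q'a+\Lambda$ of moduli $\delta_n$ and $\delta_{n+1}$. Then $q'x-qx'$ belongs to $\Lambda$. It is not zero, since $|q'x|>|qx'|$, and its modulus is at most $2q'\delta_n$. This proves i). It follows that $q_{n+1}\geq e^{\sqrt{q_n}}/K$. So $q_{n+1}\geq2q_n$ once $q_n$ exceeds a constant, which gives ii).

Let $q$ be the first index at which $\min_{j\leq k}d_j$ is attained. Either $q$ is resonant or $d_q>e^{-\sqrt k}$. This proves iii), and the upper bound in iv) follows by summation. Finally,
$$B(a)\geq\sum_n\log(1/\delta_n)\Big(\frac1{q_n}-\frac1{q_{n+1}}\Big),$$
where $1/q_{n+1}=0$ if $q_n$ is the last resonant integer. The lower bound now follows from i) and ii).
\end{proof}

\section{Convergence of the product of exponentials}

We now run the scheme. Bruno's sum appears with coefficient one because we truncate at the resonant integers as well as at the powers of two.

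\begin{theorem}\label{T:forward}
Assume $B(a)<\infty$, and let $P$ be a field with $|P|_{1,3}\leq1$. There are fields $b_j$ and a radius $r\geq e^{-B(a)-K}$ such that the product $G=e^{b_0}e^{b_1}e^{b_2}\cdots$ converges formally and satisfies
$$(D+P)G=GD,\qquad |GF|_{r/e,1}\leq2|F|_{r,2}.$$
\end{theorem}

\begin{proof}
Let $1=m_0<m_1<\cdots$ list the powers of two together with the resonant integers. Then $m_{j+1}\leq2m_j$ and $\sum m_j^{-1/2}\leq K$. Put
$$p_j=e^{\sqrt{2m_j}}\prod_{q_n\leq m_j}\delta_n^{-1},\qquad h_j=2^{-j-1},\qquad\varepsilon_j=\frac{h_j^2}{4p_j}.$$
By Lemma~\ref{L:arith}, we have $1/d_k\leq p_j$ for $k<m_{j+1}$. Define $t_0=3$, $r_0=\varepsilon_0$ and
$$t_{j+1}=t_j-h_j,\qquad r_{j+1}=r_je^{-h_j}\Big(\frac{\varepsilon_{j+1}}{4\varepsilon_j}\Big)^{1/m_{j+1}}.$$
Then $t_j\geq2$, and the limit $r$ of the decreasing sequence $(r_j)$ satisfies
$$\log\frac1r=1+\log(16p_0)+\sum_{j\geq1}\frac{\log(16p_j/p_{j-1})}{m_j}\leq B_*(a)+K .$$

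We construct fields $P_j$ of order at least $m_j$ with $|P_j|_{r_j,t_j}\leq\varepsilon_j$. By \eqref{e:schwarz}, we may take $P_0=P$. Let $Q_j$ be the sum of the terms of $P_j$ of order less than $m_{j+1}$. The operator $\ad D$ multiplies $e_\mu w^k\partial_z$ and $e_\mu w^{k+1}\partial_w$ by $\mu+ka$. So there is a field $b_j$ of order at least $m_j$ with
$$[D,b_j]=-Q_j,\qquad |b_j|_{r_j,t_j}\leq p_j\varepsilon_j=h_j^2/4 .$$
We have $e^{-b_j}(D+P_j)e^{b_j}=D+P_{j+1}$, where
$$P_{j+1}=e^{-\ad b_j}P_j-\sum_{n\geq0}\frac{(-\ad b_j)^n}{(n+1)!}Q_j .$$
This field is $P_j-Q_j$ plus terms of order at least $2m_j$, so its order is at least $m_{j+1}$. By Lemma~\ref{L:exp}, its norm at $(r_je^{-h_j},t_{j+1})$ is at most $4\varepsilon_j$. Then \eqref{e:schwarz} gives the required bound at $(r_{j+1},t_{j+1})$.

Now start from $(r,2)$ and apply $e^{b_j},\dots,e^{b_0}$ in turn, with losses $h_j,\dots,h_0$. Lemma~\ref{L:exp} gives
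$$|e^{b_0}\cdots e^{b_j}F|_{r/e,1}\leq|F|_{r,2}\prod_{i\geq0}(1-h_i/4)^{-1}\leq2|F|_{r,2}.$$
The orders of $b_j$ and $P_j$ tend to infinity. Hence each Taylor coefficient of the product is eventually constant, and the bound and the conjugacy relation pass to the limit.
\end{proof}

\begin{corollary}\label{C:suff}
If $B(a)<\infty$, then $R(1)\geq e^{-B(a)-K}$, and every neighbourhood of $C$ with normal bundle $L_a$ is linearisable.
\end{corollary}

\begin{proof}
For the first assertion take $\kappa=0$ and $P=fw\partial_w$. Then $\varphi_f=Gw$.

For the second, take the field $P$ of Lemma~\ref{L:model}. Its Fourier coefficients decay exponentially and it vanishes on $w=0$. For small $\kappa>0$, a dilation of $w$ therefore gives $|P|_{1,3}\leq1$. Choose $\mu\neq0$ in $\Lambda$. The series $\varphi=Gw$ and $Ge_\mu=e_\mu(1+O(w))$ are holomorphic near $C\times\{0\}$. Write $Ge_\mu=e_\mu e^{-\bar\mu\zeta}$ with $\zeta=O(w)$. The relations $(D+P)\varphi=a\varphi$ and $(D+P)Ge_\mu=\mu Ge_\mu$ are the two equations of Lemma~\ref{L:model}.
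\end{proof}

\section{The optimality theorem}

\begin{theorem}\label{T:main}
Let $C$ be an elliptic curve and $L$ a non-torsion line bundle of degree zero on $C$. The following are equivalent:
\begin{enumerate}
\item[i)] $L$ satisfies Bruno's condition;
\item[ii)] every neighbourhood of $C$ with normal bundle $L$ is linearisable;
\item[iii)] every neighbourhood of $C$ with normal bundle $L$ is flat;
\item[iv)] the zero section of $L$ satisfies the formal principle, that is, every neighbourhood formally isomorphic to that of the zero section is biholomorphic to it.
\end{enumerate}
If $L=L_a$ does not satisfy Bruno's condition, then the $f$ for which $X_f$ is flat form a meagre subset of $E$.
\end{theorem}

The theorem has a quantitative form.

\begin{theorem}\label{T:radius}
If $B(a)=\infty$, then $R(1)=0$. Otherwise
$$\big|\log R(1)+B(a)\big|\leq K,$$
where $K$ does not depend on $a$.
\end{theorem}

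The counterexamples can be carried to higher genus.

\begin{corollary}\label{C:genus}
Let $\pi:A\to C$ be a non-constant holomorphic map from a compact Riemann surface, and assume $B(a)=\infty$. Then $A$ has a neighbourhood with normal bundle $\pi^*L_a$ which is formally linearisable and not flat.
\end{corollary}

I do not determine the optimal condition for the other line bundles on curves of genus at least two.

\section{Proof of the optimality theorem}

\subsection*{The backward step}
Everything follows from one inequality. It says that a perturbation of size $d_q^N$, however complicated, can be placed behind the obstruction of order $q$.

\begin{proposition}\label{P:back}
There are constants $K$ and $N\geq1$, independent of $a$, such that for every $q\geq1$ and every $\eta$ with $d_q^N\leq\eta\leq1$,
$$R(\eta)\leq\Big(\frac{Kq\,d_q}{\eta}\Big)^{1/q}R(d_q^N).$$
\end{proposition}

Write $d=d_q$. Let $K_1\geq2$ be a constant to be fixed below, and put
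$$T=\frac{\eta}{K_1qd}.$$
If $T<1$, the inequality holds with $K=K_1$, because $R$ is non-increasing. So we assume $T\geq1$. Then $d\leq1/2$, and both $q$ and $T$ are at most $1/d$.

We call a quantity \emph{small} if it is at most $d^{N-c}$, where $c$ is a constant independent of $N,a,q,\eta$. A small quantity remains small when it is multiplied by a constant or by a fixed power of $q$, $T$ or $1/d$. Only finitely many exponents $c$ will occur. We take $N$ so large that each small quantity below is less than the powers of $d$ with which it is compared.

Given $g\in E$ with $|g|\leq d^N$, we shall construct $f\in E$ such that
\begin{equation}\label{e:goal}
|f|\leq\eta,\qquad\rho(f)\leq(8e^8/T)^{1/q}\rho(g).
\end{equation}
This will prove the proposition.

\subsection*{Choice of coordinates and norms}
Choose $\mu_0\in\Lambda$ such that $\omega=qa+\mu_0$ has modulus $d$. Put
$$\beta=\mu_0/q,\qquad\alpha=a+\beta=\omega/q .$$
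Then $|\beta|\leq K$. For $\lambda>0$, the substitution $v=\lambda e_\beta w$ turns $D_f$ into $\dz+(\alpha+f)v\partial_v$, and $e_\mu w^k$ into $\lambda^{-k}e_{\mu-k\beta}v^k$. The Fourier exponents now lie in $\Lambda'=\Lambda+\mathbb Z\beta$. The series which come from $C$ are exactly those invariant under
\begin{equation}\label{e:sym}
(z,v)\mapsto(z+\gamma,\ e_\beta(\gamma)v),\qquad\gamma\in\Gamma .
\end{equation}
Here $e_\beta(\gamma)$ is a $q$-th root of unity.

Let $V\subset\C$ be open, and let $F=\sum_{\mu\in\Lambda'}F_\mu(v)e_\mu(z)$ with $F_\mu$ holomorphic on $V$. For $s=2,3$ we use the Banach algebra norms
$$\|F\|^{(s)}_V=\sum_\mu\jb\mu^s\sup_V|F_\mu| .$$
Suppose that $V'$ contains the $\epsilon$-neighbourhood of $V$. Cauchy's inequalities and Taylor's formula show that, on the ball $\|c\|_V^{(s)}\leq\epsilon/2$,
\begin{equation}\label{e:comp}
\begin{gathered}
\|F(z,v+c)\|^{(s)}_V\leq2\|F\|^{(s)}_{V'},\\
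c\mapsto F(z,v+c)\ \text{ is }\ 4\epsilon^{-1}\|F\|^{(s)}_{V'}\text{-Lipschitz}.
\end{gathered}
\end{equation}

We express $g$ in the coordinate $u=e^{8/q}e_\beta w$, so that
$$D_g=\dz+(\alpha+g(z,u))\,u\partial_u .$$
On the disc $\{|u^q|<e^7\}$ we have
$$\|g\|^{(2)}\leq d^N\sup_k\,(1+k|\beta|)^2e^{-k/q}\leq Kq^2d^N,$$
which is small.

\subsection*{Pull-back by the resonant exponential}
Put
$$\Delta(v)=\operatorname{dist}\big(v^q,[1,\infty)\big),\qquad U(v)=v(1-v^q)^{-1/q}.$$
The function $U$ is holomorphic on $\{\Delta>0\}$, and it pulls $u\partial_u$ back to $v(1-v^q)\partial_v$. Consider the two fields $\mathcal D_i=\dz+F_i\partial_v$, where
$$F_1=\alpha v(1-v^q),\qquad F_0=\big(\alpha+g(z,U(v))\big)\,v(1-v^q).$$
The field $\mathcal D_1$ is defined everywhere. The field $\mathcal D_0$ is the pull-back of $D_g$, and it is defined on
$$W_0=\{|v^q|<4T,\ \Delta>1/16\}.$$
Indeed, on this set
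$$|U^q|\leq1+|1-v^q|^{-1}\leq17<e^7 .$$
The norm $\|F_0-F_1\|^{(2)}_{W_0}$ is small. Note also that $\Delta$ is $4qT$-Lipschitz on the disc $\{|v^q|<4T\}$.

\subsection*{Straightening along the slits}
We conjugate $\mathcal D_1$ to $\mathcal D_0$ on the band
$$W=\{|v^q|<4T,\ 1/16<\Delta<1/2\}.$$
On $W$, we have $\operatorname{Re}v^q>1/2$ and $v^q\notin[1,\infty)$. Hence $U^q=v^q/(1-v^q)$ avoids $(-\infty,0]$, and $1/3\leq|U^q|\leq17$. So the principal logarithm $Z=\log U^q$ is defined on $W$, and $|Z|<5$.

On each component of $W$ we have $U=\theta e^{Z/q}$ for some $q$-th root of unity $\theta$. In the coordinate $Z$,
$$\mathcal D_1=\dz+\omega\partial_Z,\qquad\mathcal D_0=\dz+\big(\omega+qg_\theta(z,Z)\big)\partial_Z,$$
where $g_\theta(z,Z)=g(z,\theta e^{Z/q})$. The function $g_\theta$ has small norm $\|\cdot\|^{(2)}$ on the whole disc $\{|Z|<7\}$. The map $Z\mapsto Z+H(z,Z)$ carries the first field to the second if
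\begin{equation}\label{e:H}
(\dz+\omega\partial_Z)H=q\,g_\theta(z,Z+H).
\end{equation}

The point is that, on a disc, the operator on the left has no small divisor other than $\omega$. For each $\mu$, let $Z_\mu$ be a point of $\{|Z|=6\}$ at which $\operatorname{Re}(\mu Z/\omega)$ is minimal. Define
$$(JF)_\mu(Z)=\frac1\omega\int_{Z_\mu}^{Z}e^{-\mu(Z-Z')/\omega}F_\mu(Z')\,dZ' ,$$
the integral being taken along a segment. There the exponential has modulus at most one. So $J$ is a right inverse of $\dz+\omega\partial_Z$ on $\{|Z|<6\}$, with norm at most $12/d$.

By \eqref{e:comp}, the map $H\mapsto qJ[g_\theta(z,Z+H)]$ is a contraction of the ball $\|H\|^{(2)}\leq1/2$. Its fixed point $H_\theta$ solves \eqref{e:H} and has small norm. Equation \eqref{e:H} and Cauchy's inequality then bound $\dz H_\theta$. They show that $\|H_\theta\|^{(3)}$ is small on $\{|Z|<5\}$.

In the coordinate $v$, the conjugacy is
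$$\chi(z,v)=v\,e^{H/q}\big(1+v^q(e^H-1)\big)^{-1/q},$$
where $H=H_\theta(z,Z(v))$ on the corresponding component of $W$. Indeed $U(\chi)=e^{H/q}U(v)$. Therefore $\|\chi-v\|^{(3)}_W$ is small, and
\begin{equation}\label{e:chi}
\mathcal D_1\chi=F_0(z,\chi)
\end{equation}
at the points of $W$ which $\chi$ sends into $W_0$.

The operator $J$ commutes with translations in $z$, and
$$g_{\theta e_\beta(\gamma)}(z+\gamma,Z)=g_\theta(z,Z).$$
By uniqueness of the fixed point, the map $(z,v)\mapsto(z,\chi)$ commutes with the action \eqref{e:sym}.

\subsection*{Filling in the slits}
Cover the disc $\{|v^q|<3T\}$ by
$$V_0=\{|v^q|<3T,\ \Delta>1/8\},\qquad V_1=\{|v^q|<3T,\ \Delta<3/8\}.$$
We first solve the linear Cousin problem. Let $\sigma$ be a Lipschitz function of $\Delta$, equal to $0$ for $\Delta\leq3/16$, equal to $1$ for $\Delta\geq5/16$, and affine in between.

For a bounded holomorphic function $c$ on $V_0\cap V_1$, let $I$ be the Cauchy transform over the disc of $c\,\partial_{\bar v}\sigma$, extended by zero. The functions $I+(1-\sigma)c$ and $I-\sigma c$ are holomorphic on $V_0$ and $V_1$ respectively. Subtract from both the $1$-jet at the origin of the first. This defines linear operators $S_0$ and $S_1$ such that
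$$S_0c-S_1c=c,\qquad S_0c=O(v^2).$$
Their norms are at most $M=KqT^3$. They commute with $c(v)\mapsto\theta^{-1}c(\theta v)$ when $\theta^q=1$. We let them act on each Fourier coefficient.

Put $\epsilon=1/(100qT)$. The $\epsilon$-neighbourhood of $V_0\cap V_1$ lies in $W$, and that of $V_0$ lies in $W_0$. By \eqref{e:comp}, the map
$$c\mapsto(\chi-v)(z,\ v+S_1c)$$
is a contraction of the ball $\|c\|^{(3)}_{V_0\cap V_1}\leq\epsilon/(2M)$. Let $c$ be its fixed point, and put $\psi_i=v+S_ic$. Then $\|\psi_i-v\|^{(3)}_{V_i}$ is small, and
\begin{equation}\label{e:glue}
\psi_0=\chi(z,\psi_1)\ \text{ on }V_0\cap V_1,\qquad\psi_0=v+O(v^2).
\end{equation}

Now shrink the covering to
$$V_0'=\{|v^q|<2T,\ \Delta>3/16\},\qquad V_1'=\{|v^q|<2T,\ \Delta<5/16\}.$$
By Cauchy's inequality, $\|\partial_v\psi_i-1\|^{(2)}_{V_i'}$ is small. We may therefore define
$$F=\frac{F_i(z,\psi_i)-\dz\psi_i}{\partial_v\psi_i}\qquad\text{on }V_i' .$$
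This says that $\mathcal D=\dz+F\partial_v$ is the pull-back of $\mathcal D_i$ by $\psi_i$. By \eqref{e:chi} and \eqref{e:glue}, the two definitions agree on $V_0'\cap V_1'$.

So $F$ is defined on the whole disc $\{|v^q|<2T\}$. By \eqref{e:comp}, the norm $\|F-F_1\|^{(2)}$ on this disc is small. Moreover $F=\alpha v+O(v^2)$. All the operations commute with \eqref{e:sym}, so $\mathcal D$ is invariant under this action.

\subsection*{Estimate for $f$}
Write
$$F=(\alpha+f)\,v,\qquad f=-\alpha v^q+\tilde f .$$
Then $\tilde f=O(v)$. By the maximum principle, $\|\tilde f\|^{(2)}$ is small on $\{|v^q|<2T\}$. Introduce $w$ by
$$v=T^{1/q}e_\beta w .$$
By invariance, $f$ is a series in $w$ with Fourier exponents in $\Lambda$, and $\mathcal D=D_f$. Its first term is $-\alpha Te_{\mu_0}w^q$, whose norm in $E$ is
$$|\alpha|\,T\jb{\mu_0}^2\leq KqdT=K\eta/K_1 .$$
We fix $K_1$ so that this is at most $\eta/2$. For the second term, Cauchy's inequalities give
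$$|\tilde f|\leq\|\tilde f\|^{(2)}\sum_{k\geq1}(1+k|\beta|)^2\,2^{-k/q}\leq Kq^3\|\tilde f\|^{(2)} .$$
This is small, hence at most $d\leq\eta/2$. So $|f|\leq\eta$.

\subsection*{Estimate for the radius}
Express $\varphi_g$ and $\varphi_f$ in the coordinates $u$ and $v$. After multiplication by $e^{8/q}e_\beta$ and $T^{1/q}e_\beta$, they become the unique invariant formal solutions
$$\hat\varphi_g=u+O(u^2),\qquad\hat\varphi_f=v+O(v^2)$$
of $D_g\hat\varphi_g=\alpha\hat\varphi_g$ and $\mathcal D\hat\varphi_f=\alpha\hat\varphi_f$. Let $r_g$ and $r_f$ be the infima over $z$ of their radii of convergence. Then
$$\min(r_g,1)\leq e^{8/q}\rho(g),\qquad\rho(f)\leq T^{-1/q}r_f .$$

The map $\Psi=U\circ\psi_0=v+O(v^2)$ carries $\mathcal D$ to $D_g$. By uniqueness,
$$\hat\varphi_f=\hat\varphi_g\circ\Psi .$$
On the disc $\{|v^q|\leq1/4\}$, the function $\psi_0/v-1$ is small, and so $|\Psi|^q\geq|v|^q/2$.

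Let $s\leq4^{-1/q}$. By the argument principle, each $\Psi(z,\cdot)$ has a holomorphic inverse which maps $\{|u|<2^{-1/q}s\}$ into $\{|v|<s\}$. Hence
$$r_g\geq2^{-1/q}\min\big(r_f,\ 4^{-1/q}\big).$$

If $r_g<8^{-1/q}$, this gives $r_f\leq2^{1/q}r_g$. If $r_g\geq8^{-1/q}$, we discard $\tilde f$ and take $f=-\alpha v^q$ instead. We still have $|f|\leq\eta$, and now $\hat\varphi_f=U$, so that $r_f=1$. In both cases
$$r_f\leq8^{1/q}\min(r_g,1).$$
This proves \eqref{e:goal}, and with it Proposition~\ref{P:back}.

\subsection*{The iterative process}
Put $\eta_1=1$ and $\eta_{n+1}=\delta_n^N$. The $\delta_n$ decrease and are less than one, so Proposition~\ref{P:back} applies with $q=q_n$ and $\eta=\eta_n$. It gives
$$R(\eta_n)\leq\Big(\frac{Kq_n\delta_n}{\eta_n}\Big)^{1/q_n}R(\eta_{n+1}).$$
Since $R\leq1$, for every $m$ we obtain
$$\log R(1)\leq-\sum_{n\leq m}\frac{\log(1/\delta_n)}{q_n}+\sum_{n\leq m}\frac{\log(Kq_n)+\log(1/\eta_n)}{q_n}.$$
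By Lemma~\ref{L:arith}~i), we have $\log(1/\eta_n)\leq N\log(Kq_n)$. By ii), the last sum is therefore bounded by a constant. By iv),
$$R(1)\leq e^{K-B(a)},$$
which means $R(1)=0$ when $B(a)=\infty$. Together with Corollary~\ref{C:suff}, this proves Theorem~\ref{T:radius}.

\subsection*{End of the proof}
In Theorem~\ref{T:main}, the implication i)$\Rightarrow$ii) is Corollary~\ref{C:suff}. Clearly ii) implies iii) and iv).

Assume now that $B(a)=\infty$. For each integer $M\geq1$, consider the closed set
$$E_M=\{f\in E:\ \sup_C|\varphi_k|\leq M^k\text{ for all }k\}.$$
Suppose that $E_M$ contains a closed ball with centre $f_0$ and radius $\epsilon\leq1$. Put $\tau=\epsilon/(1+|f_0|)$, and take any $f$ with $|f|\leq1$. For fixed $z$, the coefficient $\varphi_k$ associated with $f_0+t(f-f_0)$ is a polynomial in $t$ of degree less than $k$. It is bounded by $M^k$ for $|t|\leq\tau$, hence by $(M/\tau)^k$ at $t=1$. This gives $R(1)\geq\tau/M$, which contradicts Theorem~\ref{T:radius}.

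The union of the $E_M$ is therefore meagre. By Baire's theorem, its complement is not empty. For $f$ in this complement, Lemma~\ref{L:flat} shows that $X_f$ is formally linearisable and not flat. Thus ii), iii) and iv) all fail. This proves Theorem~\ref{T:main}.

For Corollary~\ref{C:genus}, take such an $f$. The projection $X_f\to C$ is a holomorphic submersion, so $A\times_CX_f$ is a neighbourhood of $A$ with normal bundle $\pi^*L_a$. The series $\pi^*\varphi_f$ linearises it formally.

If this neighbourhood were flat, the proof of Lemma~\ref{L:flat} would give a solution $\tilde\varphi=w+O(w^2)$ of the pull-back of \eqref{e:phi}, defined on some set $A\times\{|w|\leq r\}$. The first non-zero coefficient of $\tilde\varphi-\pi^*\varphi_f$ would be a holomorphic section of $\pi^*L_a^{1-k}$ for some $k\geq2$. This bundle has degree zero, and it is non-trivial because $\pi^*$ has finite kernel on $\operatorname{Pic}^0(C)$. It has no non-zero section, so $\tilde\varphi=\pi^*\varphi_f$. Since $\pi$ is onto, $f$ belongs to some $E_M$, a contradiction. \qed

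\end{document}
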